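\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\defterm}[1]{\textbf{#1}}

\begin{document}

\title{Corrugations And The Limits Of Contact Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57R17 (primary), and 53D10, 57R30 (secondary)}

\begin{abstract}
We introduce the notion of a \emph{corrugation} of a contact manifold, a small diffeomorphism which changes the contact form by an almost arbitrary amount. We use it to show that, on a closed manifold of dimension at least five, every contact structure can be isotoped so as to converge uniformly to any hyperplane field homotopic to it. In particular, a cooriented hyperplane field is a limit of contact structures if and only if it admits a complex structure. This gives the Eliashberg--Thurston approximation theorem in all higher dimensions, and it shows that the rigidity which accompanies that theorem in dimension three disappears. For smooth limits the convergence holds in every H\"older norm of exponent less than $1/2$.
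\end{abstract}

\maketitle

\section{Introduction}

In 1998 Eliashberg and Thurston \cite{ET} proved that a cooriented $C^2$-foliation of a closed oriented $3$-manifold is a $C^0$-limit of contact structures, the only exception being the foliation of $S^2\times S^1$ by spheres. Bowden \cite{Bowden} and Kazez and Roberts \cite{KR} extended this to foliations of lower regularity. Etnyre \cite{Etnyre} used open books to show that, conversely, every contact structure on a closed $3$-manifold arises by deforming a foliation. The theorem owes its many applications to the fact that the $C^0$-position of a plane field remembers its contact topology. Contact structures near a taut foliation are weakly fillable and hence tight \cite{ET}. Those near a given contact structure are isotopic to it, as was shown by Colin \cite{Colin}, and Vogel \cite{Vogel} proved a similar uniqueness statement near most foliations.

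In higher dimensions the passage between foliations and contact structures has been studied by Altschuler and Wu \cite{AW}, by Bertelson and Meigniez \cite{BM}, and by Cardona and Gironella \cite{CG}. Mori \cite{Mori} constructed examples on $S^4\times S^1$ from fibre connected sums of open books, see also Durst and Klukas \cite{DK}. These works treat particular manifolds or require additional structure on the foliation.

In this paper we determine all $C^0$-limits of contact structures in dimensions at least five, and we do so for each isotopy class separately. Let $M$ be a closed manifold of dimension $2n+1\geq5$, and let all hyperplane fields be cooriented. We prove the following.

\begin{list}{}{}
\item[\textbf{I.}] \textbf{Density:} If $\xi$ is a contact structure and $\eta$ is a continuous hyperplane field homotopic to $\xi$, then there is an isotopy $f_t$, $t\in[0,1)$, such that $f_t^*\xi$ converges uniformly to $\eta$ as $t\to1$ (see Theorem~\ref{thm:density}).
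\item[\textbf{II.}] \textbf{Approximation:} A hyperplane field, integrable or not, is a $C^0$-limit of contact structures if and only if it admits a complex structure as a vector bundle (see Theorem~\ref{thm:approximation}).
\item[\textbf{III.}] \textbf{Regularity:} If $\eta$ is smooth, the convergence in \textbf{I} holds in the H\"older topology $C^a$ for all $a<1/2$. The corresponding statement is false for $a>n/(n+1)$ (see Theorem~\ref{thm:density} and Proposition~\ref{prop:rigid}).
\end{list}

The contact structure in \textbf{I} is arbitrary, and it may well be tight or fillable. Thus the standard sphere converges to a foliation with dense leaves and also to an overtwisted structure, while an overtwisted sphere converges to the standard one. Colin's theorem therefore fails for every closed tight contact manifold of dimension at least five. So does the tightness of contact structures near taut foliations, and a symplectic filling whose form is merely non-degenerate on $\xi$ no longer forces $\xi$ to be tight (cf.\ Section~\ref{section:examples}).

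Our starting point is the \emph{push-off} of \cite{DK}. There the binding $B$ of an open book is moved inside $B\times D^2$ to the graph of a map $\rho e^{i\theta}$, which adds a multiple of $d\theta$ to its contact form. This is an instance of the twist of Nash \cite{Nash}, which Gromov \cite{Gromov} used to construct isocontact embeddings, and it requires two directions normal to the manifold being twisted. We observe that no normal directions are needed if the points rotate in planes tangent to the level sets of $\theta$. The twist then slides each level set along itself, so it is a diffeomorphism however fast it rotates. The planes have to be symplectic subspaces of $\xi$, and there is room for this exactly when the dimension is at least five. Since every form we produce is a pull-back of the original one, the contact condition never has to be checked.

\begin{remark}
The proof is parametric and relative (see Theorem~\ref{thm:main}). It applies to a larger class of distributions, which includes all fat distributions of rank at least four, and we present it in this generality.
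\end{remark}

The scheme of adding one primitive form at a time goes back to Nash, and the H\"older estimates follow the pattern of \cite{CDS}. McDuff \cite{McDuff} used convex integration to construct even-contact structures. That method produces some solution of a differential relation, whereas we have to remain in one isotopy class. The existence theorem of Borman, Eliashberg and Murphy \cite{BEM} gives no control on the position of the hyperplanes. It plays no role in \textbf{I}, and enters \textbf{II} only to provide one contact structure in the given homotopy class. Our construction gives no pointwise control on the differential of the contact form, so it does not yield approximations in the finer sense of \cite{CG}. We also do not know what happens for H\"older exponents between $1/2$ and $n/(n+1)$.

\section{Preliminaries}

\subsection{Distributions and forms}
Throughout, $M$ is a closed Riemannian manifold and $Q\to M$ is a Euclidean vector bundle of rank $k\geq1$. By a \defterm{form} we mean a bundle map $\alpha\colon TM\to Q$. It is called \defterm{regular} if it is surjective on each fibre. Every distribution $D$ is the kernel of a regular form with $Q=TM/D$, and a homotopy of distributions starting at $D$ is given by a homotopy of regular forms with values in this same bundle. For cooriented hyperplane fields, $Q$ is the trivial line bundle and a regular form is a nowhere vanishing $1$-form. The reader interested in contact structures may keep to this case.

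All diffeomorphisms $f$ of $M$ below come with a bundle automorphism $\hat f$ of $Q$ covering them, and we set
\[
 f^*\alpha:=\hat f^{-1}\circ\alpha\circ df .
\]
Then $\ker f^*\alpha$ is the pulled-back distribution $f^*\ker\alpha$, and $(F\circ f)^*\alpha=f^*F^*\alpha$. If $Q$ is the product bundle, we only use its given trivialisation and $\hat f=f\times\id$, so that $f^*\alpha$ is the usual pull-back.

We write $\|\gamma\|_0$ for the supremum norm of a form. Fix finitely many closed coordinate balls of diameter at most $1$ whose interiors cover $M$, and trivialise $Q$ over them. For $0<a<1$ let $\|\gamma\|_a$ be the sum of $\|\gamma\|_0$ and the largest $a$-H\"older constant of $\gamma$ in these charts. These norms are non-decreasing in $a$ and satisfy
\begin{equation}\label{eq:interpolation}
 \|\gamma\|_a\leq C\,\|\gamma\|_0^{1-a}\,\|\gamma\|_{C^1}^{a}.
\end{equation}
If forms converge in one of these norms to a regular form, then their kernels converge in the corresponding topology.

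A function $g$ is \defterm{transverse} to $\alpha$ at $x$ if
\[
 (\alpha,dg)\colon T_xM\to Q_x\oplus\R
\]
is surjective. This is an open condition on $x$ and on the value $\alpha(x)$. Where it holds, $\ker\alpha\cap\ker dg$ is a hyperplane in $\ker\alpha$, and $\alpha$ maps $\ker dg$ onto $Q$.

\subsection{Thick distributions}
The \defterm{curvature} of $D=\ker\alpha$ is the bundle map $\Omega\colon\Lambda^2D\to Q$ given by $\Omega(X,Y)=-\alpha([X,Y])$. In any local trivialisation of $Q$ it equals the restriction of $d\alpha$ to $D$.

\begin{definition}
A distribution $D$ of positive rank is \defterm{thick} if, for every $x\in M$ and every hyperplane $H\subset D_x$, the vectors $\Omega(X,Y)$ with $X,Y\in H$ span $Q_x$.
\end{definition}

The pull-back of a thick distribution under a diffeomorphism is again thick. Recall that $D$ is \defterm{fat} if $\ell\circ\Omega$ is non-degenerate for every non-zero $\ell\in Q_x^*$. Contact structures are the fat distributions of corank one.

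\begin{lemma}\label{lem:thick}
Fat distributions of rank $r\geq4$ are thick. In particular, contact structures in dimension at least five are thick.
\end{lemma}

\begin{proof}
An isotropic subspace for $\ell\circ\Omega$ has dimension at most $r/2<r-1$. Hence no non-zero $\ell$ annihilates $\Omega(\Lambda^2H)$.
\end{proof}

\section{The corrugation}\label{section:corrugation}

In this section we show how to add a form $c\,dg$ to a given form, up to a small error, by pulling back under a diffeomorphism. We first look at the model case.

\begin{example}
Consider the contact form $\alpha=dz+\frac12(x_1\,dy_1-y_1\,dx_1)+x_2\,dy_2$ on $\R^5$. Let $g$ be a function of $(x_2,y_2)$ and put $t=g/\rho^2$. The map $f$ which fixes $x_2$ and $y_2$ and sends $(x_1,y_1,z)$ to
\[
 \Big(x_1+\rho\cos t,\ \ y_1+\rho\sin t,\ \ z+\tfrac{\rho}{2}(y_1\cos t-x_1\sin t)\Big)
\]
is a diffeomorphism for every $\rho>0$. It pushes off all the contact submanifolds $\{(x_1,y_1)=\mathrm{const}\}$ simultaneously, and
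\[
 f^*\alpha=\alpha+\tfrac12\,dg+\rho\,(\cos t\,dy_1-\sin t\,dx_1).
\]
As $\rho\to0$, the maps $f$ converge locally uniformly to the identity, whereas $f^*\alpha$ converges to $\alpha+\frac12dg$.
\end{example}

For the rest of the section we fix the following data:
\begin{itemize}
\item a compact manifold $\Lambda$, possibly with corners, and a smooth family $\alpha_\lambda$, $\lambda\in\Lambda$, of regular forms with thick kernels,
\item an open set $U\subset M$, a trivialisation of $Q$ over $U$, and a smooth function $g\colon U\to\R$,
\item a smooth map $c\colon\Lambda\times U\to\R^k$ with compact support, such that $g$ is transverse to $\alpha_\lambda$ at $x$ for all $(\lambda,x)\in\supp c$,
\item an open neighbourhood $O\subset\Lambda\times U$ of $\supp c$.
\end{itemize}
After shrinking $O$ we may assume that the transversality holds on all of $O$. Every object below depends smoothly on $\lambda$, and we mostly drop $\lambda$ from the notation. Supports are taken in $\Lambda\times U$, and a dot denotes the derivative with respect to $t$.

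\subsection{A loop of vector fields}
In general there is no single field of planes in which to rotate. We therefore superpose finitely many rotations of different frequencies, and add a correction which removes their interference.

\begin{lemma}\label{lem:loop}
There are smooth families $W_t$ and $N_t$, $t\in\R/2\pi\mathbb{Z}$, of vector fields on $U$, supported in a fixed compact subset of $O$, such that
\[
 dg(W_t)=dg(N_t)=0,\qquad \alpha(W_t)=0,\qquad
 \tfrac12\,d\alpha(W_t,\dot W_t)+\alpha(\dot N_t)=c .
\]
\end{lemma}

\begin{proof}
Over $O$ the spaces $H=\ker\alpha\cap\ker dg$ form a smooth bundle of hyperplanes in $\ker\alpha$. By thickness, near each point of $O$ there are $k$ pairs $(X',Y')$ of sections of $H$ for which the vectors $d\alpha(X',Y')$ form a basis of $\R^k$. Using a partition of unity we can thus write
\[
 c=\sum_{j=1}^m c_j\,d\alpha(X_j',Y_j'),
\]
where $X_j'$ and $Y_j'$ are sections of $H$ over an open set $O_j\subset O$ and $c_j$ is a real function with compact support in $O_j$. Let $\chi_j$ have compact support in $O_j$ and be equal to $1$ on $\supp c_j$. Put $X_j=\frac2jc_jX_j'$ and $Y_j=\chi_jY_j'$, and define
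\[
 W_t=\sum_{j=1}^m\big(\cos(jt)\,X_j+\sin(jt)\,Y_j\big).
\]
Products of trigonometric functions of different frequencies have mean zero. Hence the mean of $\frac12d\alpha(W_t,\dot W_t)$ over a period is $\sum_j\frac j2\,d\alpha(X_j,Y_j)=c$, and
\[
 \kappa_t=\int_0^t\Big(c-\tfrac12\,d\alpha(W_\tau,\dot W_\tau)\Big)\,d\tau
\]
is $2\pi$-periodic in $t$. It is supported in a fixed compact subset of $O$. Over $O$ the map $\alpha\colon\ker dg\to\R^k$ is surjective, so it has a smooth linear right inverse $V$. Set $N_t=V(\kappa_t)$.
\end{proof}

For $\rho\in[0,1]$ let $\Phi_{t,\rho}$ be the time-one map of the vector field
\[
 Z_{t,\rho}=\rho\,W_t+\rho^2N_t ,
\]
with $t$ held fixed. It preserves $g$ and is the identity outside a compact subset of $U$.

\begin{lemma}\label{lem:expansion}
We have
\[
 \Phi_{t,\rho}^*\alpha=\alpha+\rho E_1
 \qquad\text{and}\qquad
 \alpha\big(\partial_t\Phi_{t,\rho}(x)\big)=\rho^2c(x)+\rho^3E_2 ,
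\]
where the form $E_1$ and the function $E_2$ are smooth in $(\lambda,x,t,\rho)$, including at $\rho=0$, are periodic in $t$, and vanish outside a fixed compact subset of $O$.
\end{lemma}

\begin{proof}
Both left-hand sides are smooth in all variables, so it suffices to determine their Taylor expansions at $\rho=0$. The first formula holds because $\Phi_{t,0}=\id$.

For the second, fix $x$ and let $\Psi(\sigma,t)$, $\sigma\in[0,1]$, be the image of $x$ under the time-$\sigma$ map of $Z_{t,\rho}$. In a chart around $x$ we have $\Psi=x+\sigma\rho W_t(x)+O(\rho^2)$, where the remainder is $\rho^2$ times a smooth function. Therefore
\[
 \partial_\sigma\Psi=\rho\,W_t(x)+O(\rho^2),\qquad
 \partial_t\Psi=\sigma\rho\,\dot W_t(x)+O(\rho^2).
\]
Since $\alpha(W_t)$ vanishes identically, $\alpha(\partial_\sigma\Psi)$ equals $\rho^2\,\alpha(N_t)\circ\Psi$ exactly. Evaluating $d\Psi^*\alpha=\Psi^*d\alpha$ on $(\partial_\sigma,\partial_t)$ gives
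\begin{align*}
 \partial_\sigma\big(\alpha(\partial_t\Psi)\big)
 &=\partial_t\big(\alpha(\partial_\sigma\Psi)\big)+d\alpha(\partial_\sigma\Psi,\partial_t\Psi)\\
 &=\rho^2\,\alpha(\dot N_t)(x)+\sigma\rho^2\,d\alpha(W_t,\dot W_t)(x)+O(\rho^3).
\end{align*}
At $\sigma=0$ we have $\partial_t\Psi=0$. Integrating over $\sigma\in[0,1]$ and using Lemma~\ref{lem:loop}, we obtain $\alpha(\partial_t\Phi_{t,\rho}(x))=\rho^2c(x)+O(\rho^3)$.
\end{proof}

\subsection{The corrugated form}
We now let the loop parameter vary rapidly from one level set of $g$ to the next.

\begin{definition}
For $\rho\in(0,1]$ the \defterm{corrugation} of amplitude $\rho$ is the time-one map $f$ of the vector field
\[
 x\longmapsto Z_{g(x)/\rho^2,\,\rho}(x),
\]
extended by zero outside $U$. It is lifted to $Q$ by means of the trivialisation over $U$, and by the identity elsewhere.
\end{definition}

This vector field is smooth and has compact support in $U$, so $f$ is a diffeomorphism of $M$ for every $\rho$.

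\begin{proposition}\label{prop:corrugation}
Let $0\leq a<1/2$. There is a constant $C$, independent of $\rho$ and $\lambda$, such that the corrugations $f_\lambda$ of amplitude $\rho$ satisfy
\begin{enumerate}[(i)]
\item $f_\lambda$ and its lift are the identity at $x$ whenever $(\lambda,x)\notin O$,
\item $\dist(f_\lambda(x),x)\leq C\rho$ for all $x$,
\item $\|f_\lambda^*\alpha_\lambda-\alpha_\lambda-c_\lambda\,dg\|_a\leq C\rho^{1-2a}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first two properties are immediate from the definition. The function $g$ is constant along the flow lines of the vector field defining $f$. Hence, for $x\in U$,
\[
 f(x)=\Phi_{t,\rho}(x)\quad\text{with}\quad t=g(x)/\rho^2 .
\]
By the chain rule and Lemma~\ref{lem:expansion},
\[
 f^*\alpha=\Phi_{t,\rho}^*\alpha+\rho^{-2}\,\alpha(\partial_t\Phi_{t,\rho})\,dg
 =\alpha+c\,dg+\rho\,(E_1+E_2\,dg),
\]
where $t=g(x)/\rho^2$ is substituted on the right. The form $E_1+E_2\,dg$ and its first derivatives in $x$ and $t$ are uniformly bounded. After the substitution the error term therefore has $C^0$-norm at most $C\rho$ and $C^1$-norm at most $C\rho^{-1}$. Now (iii) follows from \eqref{eq:interpolation}.
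\end{proof}

\section{Subdividing a homotopy}\label{section:subdivision}

Any change of a form is a finite sum of terms $c\,dg$. To apply Proposition~\ref{prop:corrugation} to each of them in turn, we need $g$ to be transverse to the sum of the preceding terms. This is where a homotopy through regular forms is used.

\begin{lemma}\label{lem:subdivision}
Let $P$ be a compact manifold, possibly with boundary, and let $\beta_{p,s}$, $(p,s)\in P\times[0,1]$, be a smooth family of regular forms whose kernels have positive rank. Then there are open sets $U_1,\dots,U_N\subset M$ with trivialisations of $Q$, smooth functions $g_i\colon U_i\to\R$, and smooth maps $c_i\colon P\times[0,1]\times U_i\to\R^k$ with compact support, such that the families
\[
 \gamma_i=\beta_{p,0}+c_1\,dg_1+\dots+c_i\,dg_i,\qquad 0\leq i\leq N,
\]
have the following properties:
\begin{enumerate}[(i)]
\item $\gamma_N=\beta_{p,s}$,
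\item $g_i$ is transverse to $\gamma_{i-1}$ at all points of $\supp c_i$,
\item $c_i(p,s,x)=0$ whenever $\beta_{p,\sigma}(x)=\beta_{p,0}(x)$ for all $\sigma\leq s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(p,s,x)$ be a point of $T=P\times[0,1]\times M$. The covectors at $x$ which vanish on $\ker\beta_{p,s}(x)$ form a proper subspace of $T_x^*M$, and there is a basis of $T_x^*M$ disjoint from this subspace. So there is a chart around $x$ all of whose coordinate functions are transverse to $\beta_{p,s}$ at $x$.

Transversality is open and $T$ is compact. We thus find finitely many charts $V_l$, with coordinate functions $g_l^\nu$ and trivialisations of $Q$, a partition of unity $(\chi_l)$ on $T$ with $\supp\chi_l\subset P\times[0,1]\times V_l$, and a number $\delta>0$ with the following property. If $(p,s,x)\in\supp\chi_l$, then each $g_l^\nu$ is transverse at $x$ to every form whose value at $x$ is within $\delta$ of $\beta_{p,s}(x)$.

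For a large integer $L$ and $0\leq r<L$ put
\[
 \Delta_r=\beta_{p,\,s(r+1)/L}-\beta_{p,\,sr/L},
\]
so that $\beta_{p,s}=\beta_{p,0}+\sum_r\Delta_r$. Expanding in the coordinates of $V_l$, write
\[
 \chi_l(p,sr/L,x)\,\Delta_r=\sum_\nu c_{r,l,\nu}\,dg_l^\nu .
\]
The terms $c_{r,l,\nu}\,dg_l^\nu$, ordered lexicographically, are the terms $c_i\,dg_i$ of the lemma. Properties (i) and (iii) are clear.

Each term is bounded by $C/L$, and both $C$ and the number of terms with a given $r$ are independent of $L$. So for $L$ large, the partial sum preceding the term $(r,l,\nu)$ is within $\delta$ of $\beta_{p,sr/L}$. On the support of $c_{r,l,\nu}$ we have $(p,sr/L,x)\in\supp\chi_l$, and (ii) follows from the choice of $\delta$.
\end{proof}

\section{The main result}\label{section:main}

We can now follow an arbitrary homotopy of regular forms by a composition of corrugations.

\begin{theorem}\label{thm:main}
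Let $P$ be a compact manifold, possibly with boundary, and let $\alpha_p$, $p\in P$, be a smooth family of regular forms with thick kernels on the closed manifold $M$. Let $\beta_{p,s}$, $s\in[0,1]$, be a smooth family of regular forms with $\beta_{p,0}=\alpha_p$. Let $S\subset P\times M$ be a closed set outside which $\beta_{p,s}$ is independent of $s$, and let $S'$ be an open neighbourhood of $S$.

Then for all $0\leq a<1/2$ and $\varepsilon>0$ there is a smooth family of diffeomorphisms $F_{p,s}$ with $F_{p,0}=\id$ such that, for all $p$ and $s$,
\begin{enumerate}[(i)]
\item $F_{p,s}(x)=x$ whenever $(p,x)\notin S'$,
\item $\dist(F_{p,s}(x),x)\leq\varepsilon$ for all $x$,
\item $\|F_{p,s}^*\alpha_p-\beta_{p,s}\|_a\leq\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
A small reparametrisation in $s$ changes the family $\beta_{p,s}$ arbitrarily little in the norm $\|\cdot\|_a$. We may therefore assume that $\beta_{p,s}=\alpha_p$ for $s\leq2s_0$, with some $s_0>0$.

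Let $g_i$, $c_i$ and $\gamma_i$ be given by Lemma~\ref{lem:subdivision}. By part (iii) of that lemma, the support of each $c_i$ lies in the open set
\[
 O=\{(p,s,x):\ (p,x)\in S',\ s>s_0\}.
\]
By part (ii) and compactness we can decrease $\varepsilon$ so that, at all points of $\supp c_i$, the function $g_i$ is transverse to every form within $\varepsilon$ of $\gamma_{i-1}$.

We construct smooth families $F^i=F^i_{p,s}$ for $0\leq i\leq N$, equal to the identity outside $O$, with
\begin{equation}\label{eq:induction}
 \dist(F^i(x),x)\leq\frac{i\varepsilon}{N},\qquad
 \|(F^i)^*\alpha_p-\gamma_i\|_a\leq\frac{i\varepsilon}{N}.
\end{equation}
Start with $F^0=\id$, and suppose that $F^{i-1}$ is given. The forms $\alpha'=(F^{i-1})^*\alpha_p$ are regular and have thick kernels, because they are pull-backs of the $\alpha_p$. By \eqref{eq:induction} and the choice of $\varepsilon$, the function $g_i$ is transverse to $\alpha'$ on $\supp c_i$. So Proposition~\ref{prop:corrugation} applies to $\alpha'$, $g_i$ and $c_i$, with $\Lambda=P\times[0,1]$. Its constant depends on $F^{i-1}$, but the amplitude is chosen afterwards. For a sufficiently small amplitude we obtain corrugations $f$ which are the identity outside $O$, move points by at most $\varepsilon/N$, and satisfy
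\[
 \|f^*\alpha'-\alpha'-c_i\,dg_i\|_a\leq\varepsilon/N .
\]
Put $F^i=F^{i-1}\circ f$. Then
\[
 (F^i)^*\alpha_p-\gamma_i=(f^*\alpha'-\alpha'-c_i\,dg_i)+(\alpha'-\gamma_{i-1}),
\]
and
\[
 \dist(F^i(x),x)\leq\dist\big(F^{i-1}(f(x)),f(x)\big)+\dist(f(x),x).
\]
This gives \eqref{eq:induction} for $i$. Since $\gamma_N=\beta_{p,s}$, the family $F^N$ is as required.
\end{proof}

Because the estimate holds along the whole homotopy, the theorem can be iterated to give a single convergent isotopy.

\begin{theorem}\label{thm:density}
Let $D$ be a thick distribution on a closed manifold, for instance a contact structure in dimension at least five. Let $\eta$ be a continuous distribution homotopic to $D$. Then there is a smooth isotopy $f_t$, $t\in[0,1)$, with $f_0=\id$, such that $f_t^*D$ converges uniformly to $\eta$ as $t\to1$. If $\eta$ is smooth, the convergence holds in $C^a$ for all $a<1/2$. Moreover, $f_t$ can be chosen to converge uniformly to a homeomorphism arbitrarily close to the identity.
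\end{theorem}

\begin{proof}
Write $D=\ker\alpha$ and $\eta=\ker\beta$, where $\alpha$ and $\beta$ are homotopic through continuous regular forms. Choose $\delta>0$ such that every form within $\delta$ of $\beta$ is regular. For $j\geq1$ choose smooth forms $\beta_j$ with $\|\beta_j-\beta\|_0\leq2^{-j-1}\delta$. If $\eta$ is smooth, take $\beta$ smooth and $\beta_j=\beta$. Let $a_j$ be an increasing sequence with limit $1/2$.

There is a smooth path of regular forms from $\alpha$ to $\beta_1$. By Theorem~\ref{thm:main} we get an isotopy from the identity to some $F_1$ such that
\begin{equation}\label{eq:stage}
 \|F_j^*\alpha-\beta_j\|_{a_j}\leq2^{-j-1}\delta
\end{equation}
holds for $j=1$. Suppose that \eqref{eq:stage} holds for some $j$. The segment from $F_j^*\alpha$ to $\beta_{j+1}$ stays within $2^{-j}\delta$ of $\beta$, so it consists of regular forms. Apply Theorem~\ref{thm:main} to this segment, with exponent $a_{j+1}$ and $\varepsilon\leq2^{-j-2}\delta$, and call the resulting isotopy $h_s$. Then $F_{j+1}=F_j\circ h_1$ satisfies \eqref{eq:stage} for $j+1$, and for all $s$ we have
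\[
 \|(F_j\circ h_s)^*\alpha-\beta\|_0\leq2^{-j+1}\delta .
\]
If $\beta$ is smooth, the same bound holds in the norm $\|\cdot\|_{a_j}$. Reparametrise these isotopies to be stationary near their ends and concatenate them on $[0,1)$. This gives $f_t$.

For the last claim fix $\varepsilon_0>0$. Choose the first isotopy $\varepsilon_0$-close to the identity. At stage $j$ choose $\varepsilon$ so small that $F_j\circ h_s$ is $2^{-j}\varepsilon_0$-close to $F_j$ and $h_s^{-1}\circ F_j^{-1}$ is $2^{-j}\varepsilon_0$-close to $F_j^{-1}$. Then $f_t$ and $f_t^{-1}$ both converge uniformly. Their limits are mutually inverse and $2\varepsilon_0$-close to the identity.
\end{proof}

\section{Application to contact topology}\label{section:contact}

From now on $M$ is closed, connected and of dimension $2n+1\geq5$, and all hyperplane fields are cooriented. We say that a contact structure $\xi$ \defterm{converges} to $\eta$ if there is an isotopy as in Theorem~\ref{thm:density}. By Lemma~\ref{lem:thick} and that theorem, this is the case as soon as $\xi$ and $\eta$ are homotopic as hyperplane fields. The converse is clear, since nearby hyperplane fields are homotopic.

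We use two existence results. By \cite[Corollary~1.3]{BEM}, every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure. By Thurston \cite{Thurston}, every hyperplane field on a closed manifold is homotopic to the tangent field of a smooth foliation, and Meigniez \cite{Meigniez} showed that in dimensions at least four the foliation can be chosen with all leaves dense.

\begin{theorem}\label{thm:approximation}
For a continuous hyperplane field $\eta$ on $M$ the following are equivalent:
\begin{enumerate}[(i)]
\item $\eta$ is a $C^0$-limit of contact structures,
\item the vector bundle $\eta$ admits a complex structure,
\item some overtwisted contact structure converges to $\eta$.
\end{enumerate}
In particular, a foliation of codimension one can be approximated by contact structures if and only if it admits a leafwise almost complex structure.
\end{theorem}

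\begin{proof}
Nearby hyperplane fields are isomorphic as vector bundles, and a contact structure is a symplectic vector bundle. So (i) implies (ii). If (ii) holds, then a smooth approximation of $\eta$ underlies an almost contact structure, and hence $\eta$ is homotopic to an overtwisted contact structure. By Theorem~\ref{thm:density} this structure converges to $\eta$. Clearly (iii) implies (i).
\end{proof}

\begin{corollary}
Let $\xi$ be any contact structure on $M$.
\begin{enumerate}[(i)]
\item $\xi$ converges to a smooth foliation all of whose leaves are dense.
\item There is an overtwisted contact structure $\xi'$ such that $\xi$ converges to $\xi'$ and $\xi'$ converges to $\xi$.
\item Every $C^0$-neighbourhood of $\xi$ meets the isotopy class of every contact structure which is homotopic to $\xi$ as a hyperplane field.
\end{enumerate}
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:density} with the existence results quoted above.
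\end{proof}

\subsection{Prescribing the position of the hyperplanes}
Let $\mathcal H$ be the space of smooth hyperplane fields on $M$ with the $C^\infty$-topology, and let $\mathcal C\subset\mathcal H$ be the space of contact structures. Given an open subset $R$ of the bundle of cooriented tangent hyperplanes, let $\mathcal H_R\subset\mathcal H$ consist of the fields with values in $R$. One may think of a neighbourhood of a foliation, or of the hyperplanes positively transverse to a flow. Denote by $\mathcal P_R$ the space of paths in $\mathcal H$ from $\mathcal C$ to $\mathcal H_R$.

\begin{corollary}
The inclusion $\mathcal C\cap\mathcal H_R\to\mathcal P_R$ of the constant paths is a weak homotopy equivalence.
\end{corollary}

\begin{proof}
We have to deform any map $(D^m,\partial D^m)\to(\mathcal P_R,\mathcal C\cap\mathcal H_R)$, through maps of pairs, into $\mathcal C\cap\mathcal H_R$. We may assume that it is given by a smooth family $\beta_{p,s}$ of nowhere vanishing $1$-forms which is independent of $s$ for $p$ near $\partial D^m$. Theorem~\ref{thm:main} provides contact forms $\alpha_{p,s}=F_{p,s}^*\beta_{p,0}$, which equal $\beta_{p,s}$ if $s=0$ or $p\in\partial D^m$. For small $\varepsilon$ the segment from $\alpha_{p,s}$ to $\beta_{p,s}$ consists of nowhere vanishing forms, and for $s=1$ their kernels lie in $R$.

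For $\sigma\in[0,1]$ consider the path which runs along the segment from $\alpha_{p,\sigma}$ to $\beta_{p,\sigma}$ and then follows $\beta_{p,s}$, $s\geq\sigma$. For $\sigma=0$ this is a reparametrisation of the given path. For $\sigma=1$ it lies in $\mathcal H_R$ and can be shrunk to its initial point. For $p\in\partial D^m$ it is constant throughout.
\end{proof}

\subsection{Higher regularity}
Some bound on the H\"older exponent is necessary. The estimate behind this is a known one for Jacobians of H\"older maps (cf.\ \cite{BN,Zust}), and we include its short proof.

\begin{proposition}\label{prop:rigid}
Let $M$ be oriented and $n/(n+1)<a<1$. If positive contact structures converge in $C^a$ to a smooth hyperplane field $\ker\beta$, then $\beta\wedge(d\beta)^n\geq0$. In particular, every homotopy class contains smooth hyperplane fields which are not such limits.
\end{proposition}

\begin{proof}
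After normalising all forms to have length one, we have positive contact forms $\alpha_j$ converging to $\beta$ in $C^a$. Let $\varphi\geq0$ be a smooth function supported in a chart. For smooth $1$-forms with compact support in this chart put
\[
 I(\gamma_0,\dots,\gamma_n)=\int\varphi\,\gamma_0\wedge d\gamma_1\wedge\dots\wedge d\gamma_n .
\]
Let $\gamma^\ell$ be the mollification of $\gamma$ at scale $\ell\in(0,1]$. Then $\|\gamma^\ell\|_0\leq C\|\gamma\|_a$ and
\[
 \|d\gamma^\ell\|_0+\|\partial_\ell\gamma^\ell\|_0\leq C\ell^{a-1}\|\gamma\|_a .
\]
Differentiate $I(\gamma_0^\ell,\dots,\gamma_n^\ell)$ with respect to $\ell$. In each term containing $d\,\partial_\ell\gamma_i^\ell$, integrate by parts to move $d$ onto $\varphi\gamma_0^\ell$. All terms are then bounded by $C\ell^{(n+1)(a-1)}\prod_i\|\gamma_i\|_a$, which is integrable over $(0,1]$. Since the value at $\ell=1$ is bounded by $C\prod_i\|\gamma_i\|_a$, we obtain
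\[
 |I(\gamma_0,\dots,\gamma_n)|\leq C\prod_i\|\gamma_i\|_a .
\]
Apply this to $\alpha_j$ and $\beta$, cut off away from $\supp\varphi$. By multilinearity, $\int\varphi\,\beta\wedge(d\beta)^n$ is the limit of the non-negative numbers $\int\varphi\,\alpha_j\wedge(d\alpha_j)^n$. This proves the first claim. For the second, note that a $C^0$-small change of $\beta$ makes $d\beta$ arbitrary at a given point.
\end{proof}

\subsection{Examples in the contact setting}\label{section:examples}

\subsubsection{Products with a circle}
Let $F$ be a closed manifold of dimension $2n\geq4$. By Theorem~\ref{thm:approximation}, the foliation of $F\times S^1$ by the fibres $F\times\{\theta\}$ is a limit of contact structures if and only if $F$ is almost complex. Thus it is such a limit for $S^6\times S^1$, in contrast to $S^2\times S^1$, and it is not for $S^4\times S^1$. If $F$ is symplectic, then we have a taut foliation with a closed $2$-form that is symplectic on the leaves. This foliation is nevertheless the limit of an overtwisted contact structure.

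\subsubsection{Binding sums}
The binding sum \cite{DK} of two open books with trivial monodromy is a manifold $F\times S^1$, where $F$ is the union of the two pages. It carries an invariant contact form $u\,d\theta+\beta$, with $u$ a function and $\beta$ a $1$-form on $F$. The pages are $F_\pm=\{\pm u\geq0\}$, and $\beta$ restricts to a contact form on their common boundary.

Suppose that $F_-$ is connected and has Euler characteristic zero. Along $\partial F_-$ the forms $\beta$ and $du$ are linearly independent. By the Poincar\'e--Hopf theorem we can therefore change $\beta$ in the interior of $F_-$ to a form $\beta'$ without zeros on $F_-$. The segments joining
\[
 u\,d\theta+\beta,\qquad u\,d\theta+\beta',\qquad d\theta+\beta',\qquad d\theta
\]
consist of nowhere vanishing forms. Hence, in dimensions at least five, the contact structure of the binding sum converges to the fibration over the circle.

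\subsubsection{Open books}
Let $\alpha$ be a contact form adapted to an open book $(B,\theta)$ on $M$. Let $\chi$ be a function which is positive away from $B$ and equals the squared radial coordinate near $B$. The forms $\alpha+\tau\chi\,d\theta$, $\tau\geq0$, are positive on the Reeb vector field of $\alpha$, and as $\tau\to\infty$ their kernels tend to the tangent spaces of the pages on compact subsets of $M\setminus B$. So every contact structure homotopic to $\ker\alpha$, tight or overtwisted, can be isotoped to lie as close as we wish to the pages on any such subset. Closeness to the pages thus says nothing about a contact structure beyond its homotopy class.

\subsubsection{Weak fillings}
Let $(W,\omega)$ be a compact symplectic manifold with boundary $M$. In dimension three, $W$ is a weak filling of $\xi=\ker\alpha$ if $\alpha\wedge\omega>0$, and this forces $\xi$ to be tight. In higher dimensions Massot, Niederkr\"uger and Wendl \cite{MNW} require that $\alpha\wedge(\omega+\tau\,d\alpha)^n>0$ for all $\tau\geq0$. Our results show that the condition for $\tau=0$ alone is purely homotopical.

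Indeed, the $1$-forms $\beta$ with $\beta\wedge\omega^n>0$ on $M$ make up a non-empty, convex and $C^0$-open set. They determine one homotopy class of hyperplane fields. By Theorem~\ref{thm:density}, every contact structure in this class is isotopic to one on which $\omega$ is symplectic and positively oriented. For instance, the boundary of the standard symplectic ball of dimension at least six carries an overtwisted contact structure with this property.

\end{document}
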